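\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\LD}{\mathrm{LD}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\odds}{odds}

\begin{document}

\title[Low-Degree Thresholds Are Circuit Thresholds]{Low-Degree Thresholds Are Circuit Thresholds:\\ from Planted Clique to every Hidden Subset Problem}
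\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a hidden subset problem one must detect a set, drawn from a known prior, from its union with independent noise. We prove that for every such problem the low-degree method locates the computational threshold of a natural class of circuits: bounded-depth Boolean circuits with a limited number of threshold gates, which may have arbitrary weights and positions. If the degree-$d$ advantage is bounded at some noise level, then circuits of size $2^d$ with $g$ threshold gates fail once the odds of the noise are multiplied by a polynomial in $d$ and $g$. No symmetry of the prior is assumed. We also prove a converse: if the degree-$d$ advantage cannot be made small by conditioning the prior, then a depth-two circuit with one threshold gate succeeds once the noise is divided by $O(d)$.

This gives unconditional circuit lower bounds inside the conjectured hard phases of several models, for a class of circuits that succeeds in their easy phases.
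\begin{itemize}
\item[(a)] (Planted clique) For $k\le n^{1/2-\epsilon}$, detecting or recovering a $k$-clique planted in $G(n,1/2)$ requires size $n^{\Omega(\log n/\log\log n)}$ with polylogarithmically many threshold gates, and superpolynomial size with $n^{o(1)}$ of them.
\item[(b)] (Planted subgraphs) The same detection bounds hold for every planted graph with maximum degree at most $n^{1/2-\epsilon}$ and at most $n^{1-\epsilon}$ edges. Both exponents are optimal.
\item[(c)] (Planted dense subgraph) Below the log-density threshold, depth-$D$ circuits with $n^{\Omega(1/D)}$ threshold gates require size $\exp(n^{\Omega(1/D)})$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Many statistical problems appear to have a hard phase, in which the signal can be found by exhaustive search but by no efficient method. The standard tool for predicting where this phase lies is the low-degree method \cite{BHK,Hop,KWB,Wein}. It compares the means of low-degree polynomials under the null and the planted law. Its predictions match the best known algorithms in a large number of models. However, a statement about means and variances does not by itself exclude any test. Even the thresholding of a single polynomial is listed as an open problem in Wein's survey \cite{Wein}.

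Circuit complexity offers lower bounds against an actual model of computation. Gamarnik, Mossel and Zadik \cite{GMZ} showed that sharp thresholds force bounded-depth circuits to be large. They applied this to hidden subset problems with an all-or-nothing transition, and asked for circuit lower bounds that explain computational-statistical trade-offs. Two things separate their theorem from that goal. First, it concerns a narrow window around the \emph{information-theoretic} threshold, and says nothing about the rest of the hard phase. Second, as they discuss, $\mathcal{AC}_0$ cannot compare a sum with a threshold, so it omits the most basic statistical tests. Indeed $\mathcal{AC}_0$ fails to detect planted cliques of size $n^{0.99}$ \cite{CF}, although counting edges suffices.

Here we address both points. We allow threshold gates, and we show that the resulting class has the computational threshold that the low-degree method predicts.

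Let $S\subseteq[N]$ be drawn from a prior $\cP$. Independently, let $X\subseteq [N]$ contain each element with probability $q$. The task is to distinguish $X\cup S$ from $X$. The squared degree-$d$ advantage of this problem is
\begin{equation}\label{eq:LD}
\LD_d(\cP,q)=\max_{\deg f\le d}\frac{(\E f(X\cup S)-\E f(X))^2}{\Var f(X)}
=\sum_{1\le|T|\le d}\P(T\subseteq S)^2\Big(\frac{1-q}{q}\Big)^{|T|}.
\end{equation}
Write $\odds(q)=q/(1-q)$.

\begin{theorem}[Informal version of Theorem \ref{thm:main}]\label{thm:informal}
Let $\cP$ be any prior with $\LD_d(\cP,q_0)\le1$. If
\[
\odds(q)\ge \big((g+1)d/\epsilon\big)^{O(D)}\odds(q_0),
\]
then no circuit of depth $D$ and size $2^d$ with $g$ threshold gates distinguishes $X\cup S$ from $X$ at noise level $q$ with advantage more than $\epsilon$.
\end{theorem}

The correspondence between degree $d$ and size exponential in $d$ is the one proposed in the low-degree conjecture \cite{Hop,KWB}. For unrestricted algorithms and general planted laws that conjecture needs extra hypotheses, and its quasi-polynomial form is false \cite{BHJK}. Theorem \ref{thm:informal} needs no hypothesis on $\cP$.

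Several earlier works derive rigorous consequences from moment information. Brennan, Bresler, Hopkins, Li and Schramm \cite{BBH} relate it to statistical query algorithms. Diakonikolas, Kane, Liu and Pittas \cite{DKLP} rule out polynomial threshold tests for non-Gaussian component analysis, and ask for such bounds in other models. Hsieh, Kane, Kothari, Li, Mohanty and Tiegel \cite{HKK} treat symmetric laws on vectors, and constant-size subgraph statistics of Gaussian matrices. Chen and Li \cite{CL} study noisy planted subgraphs in connection with treewidth. On the circuit side, Braverman \cite{Bra} showed that matching polylogarithmically many moments fools $\mathcal{AC}_0$. The exponent of the logarithm grows with the depth, so this does not apply to planted clique, whose advantage diverges at degree $O(\log^2n)$. Circuits with few threshold gates have been studied for functions such as parity \cite{ABFR,GS}.

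Our proof shows that planting typically leaves the output of the circuit unchanged, when the same noise $X$ is used on both sides. It has three parts.

The first is a comparison principle (Lemma \ref{lem:transfer}). It transfers an $\ell_2$ bound on Taylor coefficients over a set with independent elements to an $\ell_1$ bound over the hidden set $S$. The price is exactly the low-degree advantage. The argument is related to the second moment proof of the spread lemma by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

The second is that a random restriction makes a real polynomial on the cube almost constant in relative $L^2$ norm, with a loss only polynomial in the degree (Lemma \ref{lem:restrict}). In Gaussian space this is the local hyperconcentration theorem of O'Donnell, Servedio, Tan and Kane \cite{OST}; see also \cite{KM}. On the cube, the restriction lemmas of \cite{Kane,KKL} lose at least exponentially in the degree. We start from the recent proof of the asymptotic Gotsman--Linial conjecture \cite{GL}, which controls the sign of a polynomial. We add a determinant argument that controls its magnitude.

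The third part combines these with H\aa stad's switching lemma \cite{Has}, and with Rossman's device of passing to fan-in two and examining the first complicated gate \cite{Ros}.

\subsection{Converse: the threshold is determined}

The advantage \eqref{eq:LD} can be large only because of a rare event, and it is standard to remove such events by conditioning \cite{BEH,DMW}. We show that this is the only obstruction. Let $q_*$ be the least noise level at which the degree-$d$ advantage can be made at most $1$ by conditioning on an event of probability $\alpha$.

\begin{theorem}[Informal version of Corollary \ref{cor:threshold}]
For every prior, a depth-two circuit of size $N^{O(d)}$ with one threshold gate has advantage nearly $1-\alpha$ when $q\ll q_*/d$. No bounded-depth circuit of size $2^d$ with $g$ threshold gates does noticeably better than $1-\alpha$ when $\odds(q)\ge\mathrm{poly}(d,g)\odds(q_*)$.
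\end{theorem}

Suppose that $q_*\le1/2$. Then for quasi-polynomial size and polylogarithmically many threshold gates, the critical noise level is determined up to polylogarithmic factors. At this resolution, extra depth and extra threshold gates do not help.

\subsection{Circuit lower bounds for planted clique and other planted subgraphs}

A $k$-clique planted in $G(n,1/2)$ is identifiable once $k\ge(2+\epsilon)\log n$, while known polynomial-time algorithms need $k=\Omega(\sqrt n)$ \cite{AKS}. For $k\gg\sqrt n$, one threshold gate detects the clique by counting edges. For $k\gg\sqrt{n\log n}$, one threshold gate per vertex recovers it from the degrees \cite{Kuc}. Earlier lower bounds for bounded-depth circuits \cite{Ros,CF,GMZ} exclude these gates.

\begin{theorem}[Informal, see Theorems \ref{thm:subgraph} and \ref{thm:recovery}]
Let $k\le n^{1/2-\epsilon}$. Bounded-depth circuits with polylogarithmically many threshold gates per output need size $n^{\Omega(\log n/\log\log n)}$ to detect a planted $k$-clique in $G(n,1/2)$, or to recover a constant fraction of it. With $n^{o(1)}$ threshold gates per output they need superpolynomial size.
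\end{theorem}

Exhaustive search detects with size $n^{O(\log n)}$, so the exponent is optimal up to the factor $\log\log n$. For detection, the clique can be replaced by any graph, and only its maximum degree and number of edges matter. Yu, Zadik and Zhang \cite{YZZ} proved that star counts are optimal among constant-degree polynomials for any planted graph. Theorem \ref{thm:subgraph} is a counterpart for circuits, on the polynomial scale.

\subsection{Circuit lower bounds for planted dense subgraph}

Plant $G(n^b,n^{-t})$ in $G(n,n^{-a})$, where $0<a<1$ and $0<b<1/2$. If $t<ab$, searching for a fixed subgraph detects it. The regime $t>ab$ is conjectured to be hard. It is the log-density barrier for densest $k$-subgraph \cite{BCC}, and it is known to be hard for low-degree polynomials \cite{DMW}.

\begin{theorem}[Informal, see Theorem \ref{thm:dense}]
If $t>ab$, then depth-$D$ circuits with $n^{\Omega(1/D)}$ threshold gates need size $\exp(n^{\Omega(1/D)})$ to detect the planted subgraph.
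\end{theorem}

\subsection{Notation}

We identify subsets with their indicator vectors. A \emph{$\rho$-random subset} of $V$ contains each element of $V$ independently with probability $\rho$. We write $\log$ for the logarithm in base $2$, and $C,c$ for positive universal constants that may change between statements.

For a function $f$ on the cube, $f|_{R,x}$ is the function on $\{0,1\}^R$ obtained by fixing the coordinates outside $R$ as in $x$. Norms, variances and Fourier coefficients of such functions refer to the uniform measure unless stated otherwise. Let $x^U$ be $x$ with the coordinates in $U$ flipped, and put
\[
\partial_Tf(x)=\sum_{U\subseteq T}(-1)^{|T\setminus U|}f(x^U).
\]
These are the coefficients of the multilinear polynomial $U\mapsto f(x^U)$. We have
\begin{equation}\label{eq:taylor}
f(x^W)=\sum_{T\subseteq W}\partial_Tf(x),\qquad
\E_{x\text{ uniform}}(\partial_Tf(x))^2=4^{|T|}\sum_{U\supseteq T}\hat f(U)^2 .
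\end{equation}

\section{Main Result}

\begin{definition}
A \emph{circuit} consists of AND gates, OR gates and threshold gates, all of unbounded fan-in. Any wire may be negated. A threshold gate with inputs $y_j$ outputs $\one\{w_0+\sum_jw_jy_j\ge0\}$, where the weights are arbitrary real numbers. The \emph{size} is the number of wires, and the \emph{depth} is the largest number of gates on a path. The \emph{advantage} of $\cC$ is $|\E\,\cC(X\cup S)-\E\,\cC(X)|$.
\end{definition}

For $B\ge1$ define
\[
\LD_d(\cP,q;B)=\sum_{1\le|T|\le d}\P(T\subseteq S)^2\Big(\frac{B}{\odds(q)}\Big)^{|T|}.
\]
This is \eqref{eq:LD} at the noise level whose odds are $B$ times smaller.

\begin{theorem}\label{thm:main}
Let $\cP$ be any prior on subsets of $[N]$, and let $q\in(0,1)$. Let $d\ge2$ and $D\ge1$ be integers, and let $\lambda\ge1$. Let $\cC$ be a circuit of depth at most $D$ and size at most $\lambda^{d/8}$ with $g$ threshold gates. Then
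\begin{multline*}
\P\big(\cC\text{ is not constant on }\{Y:X\subseteq Y\subseteq X\cup S\}\big)\\
\le4\sqrt{\LD_d(\cP,q;\lambda^{D+1})}+C(g+1)\,d^4\lambda^{-1/56}.
\end{multline*}
In particular, the advantage of $\cC$ obeys the same bound.
\end{theorem}

\begin{remark}
The proof shows that all threshold gates are simultaneously constant on the interval. Their values may therefore be post-processed by an arbitrary function. The bound also holds if an adversary who sees $X$ and $S$ chooses which part of $S$ to plant.
\end{remark}

\begin{remark}
The proof counts only the wires entering AND and OR gates. It works unchanged if the inputs of the circuit are decision trees of depth at most $d/2$. Thus, with $D=g=1$, the theorem covers the sign of any real polynomial of degree at most $d/2$, however many monomials it has.
\end{remark}

\begin{remark}
The theorem is not a lower bound against all efficient algorithms. It does not allow parity gates, and the number of threshold gates is limited by a power of the slack $\lambda$. Removing that limit would give superpolynomial lower bounds for $\mathcal{TC}_0$. We have not optimized the numerical exponents.
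\end{remark}

\subsection{Converse}

For $\alpha\in(0,1)$, call a prior $\cP'$ an \emph{$\alpha$-part} of $\cP$ if $\cP'(S)\le\cP(S)/\alpha$ for all $S$. For example, conditioning on an event of probability at least $\alpha$ gives an $\alpha$-part.

\begin{theorem}\label{thm:converse}
Let $0<q\le q'<1$. Suppose that $\LD_d(\cP',q')\ge K>0$ for every $\alpha$-part $\cP'$ of $\cP$. Then there is a polynomial $Q$ of degree at most $2d$ such that, at noise level $q$,
\[
\P\big(Q(X)\ge K/4\big)\le\frac4K,\qquad
\P\big(Q(X\cup S)\ge K/4\big)\ge1-\alpha-\frac{9dq}{q'} .
\]
\end{theorem}

Assume that $\cP(\emptyset)<\alpha$. The minimum of $\LD_d(\cP',q)$ over all $\alpha$-parts is then positive. Dividing $\odds(q)$ by $B\ge1$ multiplies it by a factor between $B$ and $B^d$. Hence it equals $1$ at a unique noise level $q_*=q_*(\cP,d,\alpha)$.

\begin{corollary}\label{cor:threshold}
Let $N,d\ge2$ and $\epsilon\in(0,1)$.
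\begin{itemize}
\item[(1)] If $q\le\epsilon^2q_*/d$, then some depth-two circuit of size $N^{O(d)}$ with one threshold gate has advantage at least $1-\alpha-13\epsilon$.
\item[(2)] If $\odds(q)\ge((g+1)d/\epsilon)^{CD}\odds(q_*)$, then every circuit of depth $D$ and size at most $2^d$ with $g$ threshold gates has advantage at most $1-\alpha+\epsilon$.
\end{itemize}
\end{corollary}

\section{Applications}

In this section the coordinates are the edges of the complete graph on $[n]$, where $n\ge4$. Thus $X$ is the random graph $G(n,q)$.

\subsection{Planted subgraphs and planted clique}

\begin{theorem}\label{thm:subgraph}
Let $q=1/2$. Let $S$ be the edge set of a uniformly random copy of a graph $H$ with at most $n$ vertices, $m\ge1$ edges and maximum degree $\Delta$.
\begin{itemize}
\item[(1)] Suppose that $\Delta\le\sqrt n/L$ and $2m\le n/L^2$. Let $\cC$ have depth $D$, size $s$ and $g$ threshold gates, and put $M=(g+1)\log n$. If
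\begin{equation}\label{eq:hyp}
L\ge M^{CD}\qquad\text{and}\qquad\log s\le\frac{c\log^2L}{D^2\log M},
\end{equation}
then $\P(\cC(X\cup S)\ne\cC(X))\le C/\log n$.
\item[(2)] Fix $\epsilon>0$. If $\Delta\ge n^{1/2+\epsilon}$ or $m\ge n^{1+\epsilon}$, then a polynomial-size circuit of depth at most two with one threshold gate has advantage $1-o(1)$.
\end{itemize}
\end{theorem}

For the $k$-clique we may take $L=\sqrt n/k$. In the next theorem the limit on threshold gates applies to each output separately, so the degree algorithm of \cite{Kuc} belongs to the class.

\begin{theorem}\label{thm:recovery}
Let $q=1/2$ and $k\ge2$. Let $A$ be a uniformly random $k$-subset of $[n]$, and let $S$ be the clique on $A$. For each vertex $v$, let $\cC_v$ be a circuit satisfying \eqref{eq:hyp} with $L=\sqrt n/k$. Put $\hat A=\{v:\cC_v(X\cup S)=1\}$. Then
\[
\E\big[|\hat A\cap A|\,\one\{|\hat A|\le k\}\big]\le\frac{Ck}{\sqrt{\log n}} .
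\]
\end{theorem}

\subsection{Planted dense subgraph}

\begin{theorem}\label{thm:dense}
Fix $a\in(0,1)$, $b\in(0,1/2)$ and $t>ab$. Let $q=n^{-a}$. Let $S$ be an $n^{-t}$-random subset of the edges inside a uniformly random set of $k=\lceil n^b\rceil$ vertices. There is $\delta=\delta(a,b,t)>0$ such that, for every fixed $D$, circuits of depth $D$ and size at most $\exp(n^{\delta/D})$ with at most $n^{\delta/D}$ threshold gates have advantage $o(1)$.
\end{theorem}

\section{Proof of the main result, Theorem \ref{thm:main}}

We use three lemmas. The first is proved in Section \ref{sec:omitted} and the second in Section \ref{sec:restrict}.

\begin{lemma}[Comparison]\label{lem:transfer}
Let $W$ be any random subset of a finite set $Z$, and let $R$ be a $\sigma$-random subset of $Z$. Let $T$ range over the subsets of $Z$ with $1\le|T|\le d$. Let $a_T\ge0$, and put $\Lambda=\sum_T\P(T\subseteq W)^2\sigma^{-|T|}$. Then
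\[
\P\Big(\sum_{T\subseteq R}a_T^2\ge1\Big)<\frac12
\qquad\Longrightarrow\qquad
\P\Big(\sum_{T\subseteq W}a_T\ge1\Big)\le4\sqrt\Lambda .
\]
\end{lemma}

\begin{lemma}[Restrictions of polynomials]\label{lem:restrict}
Let $p$ be a real polynomial of degree at most $r$ on a cube, where $r\ge1$. Let $x$ be uniform, and let $R$ be an independent $\rho$-random set of coordinates. For every $\eta\in(0,1]$,
\[
\P\big(\Var(p|_{R,x})>\eta\,\|p|_{R,x}\|_2^2\big)\le Cr^4\eta^{-3}\rho^{1/14}.
\]
\end{lemma}

\begin{lemma}[Switching lemma \cite{Has}, see {\cite[Chapter 4]{OD}}]\label{lem:switch}
Let $f$ be a DNF or CNF of width at most $r$. Let $x,R$ be as above, with $\rho\le1/5$. Then $f|_{R,x}$ has decision tree depth at least $j$ with probability at most $(5\rho r)^j$.
\end{lemma}

Put
\[
r=\lfloor d/2\rfloor,\qquad G=g+1,\qquad\eta=\lambda^{-1/56},\qquad B=\lambda^{D+1}.
\]
We may assume that $Gd^4\eta\le1/2$, since otherwise the bound is trivial. In particular $\eta\le1/2$, $5r\le\sqrt\lambda$ and $G/\lambda\le\eta$.

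AND and OR are threshold functions, so we may regard the output gate as a threshold gate. There are then at most $G$ threshold gates. By increasing $w_0$ slightly, we arrange that the affine form of each of them is nonzero on all Boolean inputs.

For an AND gate with inputs $y_1,\dots,y_m$, call the partial conjunctions $y_1\wedge\dots\wedge y_i$, for $i\le m$, its \emph{nodes}. Define the nodes of an OR gate in the same way. There are at most $\lambda^{d/8}$ nodes in total.

\subsection{A criterion for being constant}

Fix an input $x$. The \emph{circuit frozen at $x$} is obtained by replacing the output of every threshold gate by its value on $x$. In the frozen circuit each node $f$ computes a Boolean function $f^x$. The affine form entering a threshold gate $\gamma$ computes a real function $p^x_\gamma$, and $p_\gamma^x(x)\ne0$.

For $1\le|T|\le d$, let $a_T(x)$ be the larger of
\[
\max_\gamma\frac{|\partial_Tp^x_\gamma(x)|}{|p^x_\gamma(x)|}
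\qquad\text{and}\qquad
\one\big\{|T|>r\text{ and }\partial_Tf^x(x)\ne0\text{ for some node }f\big\}.
\]
All sums of these weights below are over sets with $1\le|T|\le d$.

\begin{lemma}\label{lem:criterion}
If $\sum_{T\subseteq W}a_T(x)<1$, then every threshold gate of $\cC$ is constant on $\{x^U:U\subseteq W\}$.
\end{lemma}

\begin{proof}
We first show that on this subcube every $f^x$ has degree at most $r$. This holds for input variables and constants. Take the nodes in topological order. Each is the AND or OR of at most two earlier functions, possibly negated, so it has degree at most $2r\le d$. Since $a_T(x)<1$, its coefficients $\partial_Tf^x(x)$ with $T\subseteq W$ and $r<|T|\le d$ vanish. Its degree is therefore at most $r$.

Consequently each $p_\gamma^x$ has degree at most $r$ on the subcube. By \eqref{eq:taylor}, for $U\subseteq W$,
\[
|p^x_\gamma(x^U)-p^x_\gamma(x)|\le|p_\gamma^x(x)|\sum_{T\subseteq U}a_T(x)<|p^x_\gamma(x)| .
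\]
So $p_\gamma^x$ has constant sign on the subcube.

Now evaluate the original circuit on $x^U$, gate by gate. If all earlier threshold gates have their values from $x$, then the form entering $\gamma$ equals $p_\gamma^x(x^U)$. Hence $\gamma$ also has its value from $x$.
\end{proof}

\subsection{The weights on an independent random set}

Put $\beta=\min\{q,1-q\}$. We generate $X$ as follows. Let $V_0$ be a $2\beta$-random subset of $[N]$. The bits of $X$ in $V_0$ are uniform. The other bits equal $0$ if $q\le1/2$, and $1$ otherwise.

For $j=1,\dots,D+1$, let $V_j$ be a $(1/\lambda)$-random subset of $V_{j-1}$, chosen independently of $X$ given $V_0$. Put $R=V_{D+1}$.

\begin{lemma}\label{lem:random}
We have $\P\big(\sum_{T\subseteq R}a_T(X)^2\ge1\big)\le CGr^4\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal H_j$ consist of $V_0,\dots,V_j$ and the bits of $X$ outside $V_j$. Given $\mathcal H_j$, the bits of $X$ in $V_j$ are uniform and independent of the later sets. The \emph{level} of a gate is the largest number of gates on a path ending at it.

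We simplify the circuit in rounds $j=1,\dots,D$. After round $j$, unless the process has aborted, the following will hold. Each threshold gate $\gamma$ of level at most $j$ has been replaced by a constant $b_\gamma$ determined by $\mathcal H_j$. With these replacements, each node of a gate of level at most $j$ is a decision tree of depth at most $r$ in the variables $V_j$.

Consider round $j$. A node at level $j$ is a DNF or CNF of width at most $r$ in the variables $V_{j-1}$. We abort if its restriction to $V_j$ has decision tree depth more than $r$. By Lemma \ref{lem:switch}, the total probability of aborting in any round is at most
\[
\lambda^{d/8}(5r/\lambda)^{r+1}\le\lambda^{d/8-(r+1)/2}\le\lambda^{-d/8}\le\eta .
\]

The form entering a threshold gate $\gamma$ at level $j$ is a polynomial of degree at most $r$ in the variables $V_{j-1}$, and it is determined by $\mathcal H_{j-1}$. Let $h_\gamma$ be its restriction to $V_j$, which is nowhere zero. Put $\mu_\gamma=\E h_\gamma$ and $b_\gamma=\one\{\mu_\gamma\ge0\}$. This completes the round.

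For each $\gamma$ that the process reaches, we exclude three events.
\begin{itemize}
\item[(i)] $\Var h_\gamma>\eta\|h_\gamma\|_2^2$. By Lemma \ref{lem:restrict} this has probability at most $Cr^4\eta^{-3}\lambda^{-1/14}=Cr^4\eta$. Outside this event, $\mu_\gamma^2\ge\|h_\gamma\|_2^2/2$.
\item[(ii)] Event (i) does not occur, and $|h_\gamma(X)-\mu_\gamma|\ge|\mu_\gamma|/2$. By Chebyshev's inequality given $\mathcal H_j$, this has probability at most $8\eta$.
\item[(iii)] $\sum_{\emptyset\ne T\subseteq R}(\partial_Th_\gamma(X))^2\ge\|h_\gamma\|_2^2/(8G)$. Given $\mathcal H_j$, the set $R$ is a random subset of $V_j$ of density at most $1/\lambda$. By \eqref{eq:taylor}, the conditional mean of the sum is at most
\[
\sum_U\big((1+4/\lambda)^{|U|}-1\big)\hat h_\gamma(U)^2\le\frac{8r}{\lambda}\|h_\gamma\|_2^2 .
\]
So the event has probability at most $64Gr/\lambda\le64r\eta$.
\end{itemize}

With probability at least $1-CGr^4\eta$, the process does not abort and none of these events occurs. In that case $h_\gamma(X)$ has the sign of $\mu_\gamma$ for every $\gamma$. By induction on the level, $b_\gamma$ is then the true value of $\gamma$ on $X$. So the simplified circuit is the circuit frozen at $X$.

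Its nodes have degree at most $r$ in the variables $R$. Hence the indicator in the definition of $a_T(X)$ vanishes for $T\subseteq R$. Also $h_\gamma(X)^2\ge\mu_\gamma^2/4\ge\|h_\gamma\|_2^2/8$. Therefore
\[
\sum_{T\subseteq R}a_T(X)^2\le\sum_\gamma\frac{1}{h_\gamma(X)^2}\sum_{\emptyset\ne T\subseteq R}(\partial_Th_\gamma(X))^2<1. \qedhere
\]
\end{proof}

\subsection{Putting it all together}

Condition on $X=x$, and let $Z=[N]\setminus x$. Then $R\setminus x$ is a $\sigma$-random subset of $Z$, where $\sigma=\beta/((1-q)B)$. Call $x$ \emph{good} if
\[
\P\Big(\sum_{T\subseteq R\setminus x}a_T(x)^2\ge1\ \Big|\ X=x\Big)<\frac12 .
\]
By Lemma \ref{lem:random} and Markov's inequality, $X$ fails to be good with probability at most $2CGr^4\eta$.

For good $x$, apply Lemma \ref{lem:transfer} with $W=S\setminus x$, and then Lemma \ref{lem:criterion}. The conditional probability that $\cC$ is not constant between $x$ and $x\cup S$ is at most $4\sqrt{\Lambda_x}$, where
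\[
\Lambda_x=\sum_{\substack{T\cap x=\emptyset\\ 1\le|T|\le d}}\P(T\subseteq S)^2\sigma^{-|T|}.
\]
We have $\P(T\cap X=\emptyset)=(1-q)^{|T|}$. Since $\beta\ge q(1-q)$, we also have $(1-q)/\sigma\le B/\odds(q)$. Hence $\E\Lambda_X\le\LD_d(\cP,q;B)$. The theorem follows from Jensen's inequality. \qed

\section{Proof of the restriction lemma, Lemma \ref{lem:restrict}}\label{sec:restrict}

We need two facts about a polynomial $p$ of degree at most $r$ on $\{0,1\}^m$, where $r\ge1$. In both, $z$ is uniform, and $z'$ is obtained from $z$ by flipping one uniformly random coordinate. We use the convention $\sgn(0)=1$. The proofs are in Section \ref{sec:omitted}.

\begin{lemma}[Signs; the asymptotic Gotsman--Linial bound \cite{GL}]\label{lem:sign}
We have
\[
\P\big(\sgn p(z)\ne\sgn p(z')\big)\le 6r/\sqrt m .
\]
\end{lemma}

\begin{lemma}[Magnitudes]\label{lem:scale}
If $p$ is nowhere zero, then
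\[
\P\big(\big|\ln|p(z)|-\ln|p(z')|\big|>m^{5/2}\big)\le64r/\sqrt m .
\]
\end{lemma}

Both lemmas have a \emph{block form}. Let $p$ be a polynomial of degree at most $r$ on any cube, and fix $m$ disjoint blocks of coordinates. Then the same bounds hold for a uniform point and the point obtained from it by resampling a uniformly random block.

To see this, draw two independent values for each block and one value for the remaining coordinates. Let $z_i$ select between the two values of block $i$. Each original bit is an affine function of at most one $z_i$, so $p$ has degree at most $r$ in $z$. Flipping $z_i$ has the same law as resampling block $i$.

\subsection{Relative stability under noise}

\begin{lemma}\label{lem:stable}
Let $P$ be a polynomial map of degree at most $r$ from a cube to a Euclidean space. Let $x$ be uniform, and obtain $y$ by resampling a $\rho$-random set of its coordinates. For $\kappa\in(0,1]$,
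\[
\P\big(\|P(x)-P(y)\|>\kappa\|P(x)\|\big)\le Cr\rho^{1/14}/\kappa .
\]
\end{lemma}

\begin{proof}
First let $P=p$ be scalar and nowhere zero. Put $m=\lfloor\rho^{-1/7}\rfloor$. Independently for each coordinate, assign each label $(i,j)\in[m]\times[m^6]$ with probability $\rho$, and no label with the remaining probability. We may take the resampled set to be the coordinates labeled $(1,1)$.

Let $\Gamma$ be the set of coordinates whose first label is $1$. Obtain $x'$ from $x$ by an independent resampling of $\Gamma$. By the block form of Lemma \ref{lem:scale} and the symmetry of the labels, the event
\[
\mathcal G=\big\{\big|\ln|p(x)|-\ln|p(x')|\big|\le m^{5/2}\big\}
\]
has probability at least $1-64r/\sqrt m$.

Condition on $\Gamma$ and $x'$. The bits of $x$ in $\Gamma$ are still uniform. Apply the block form of Lemma \ref{lem:sign} to $p-t$, with the $m^6$ blocks given by the second labels. It shows that any fixed real $t$ lies strictly between $p(x)$ and $p(y)$ with probability at most $6r/m^3$.

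We integrate this bound against $dt/|t|$ over
\[
J=\big\{t\ne0:\big|\ln|t|-\ln|p(x')|\big|\le m^{5/2}+1\big\}.
\]
The total mass of $J$ is at most $8m^{5/2}$. On $\mathcal G$, every $t$ within $|p(x)|/2$ of $p(x)$ belongs to $J$ and satisfies $|t|\le\frac32|p(x)|$. So on $\mathcal G$ the points of $J$ between $p(x)$ and $p(y)$ have mass at least $\frac13\min\{1,|p(x)-p(y)|/|p(x)|\}$. It follows that
\[
\E\min\Big\{1,\frac{|p(x)-p(y)|}{|p(x)|}\Big\}\le\frac{64r}{\sqrt m}+3\cdot8m^{5/2}\cdot\frac{6r}{m^3}\le Cr\rho^{1/14}.
\]
Markov's inequality gives the lemma in this case. The event in the lemma is defined by a strict inequality. So the case where $p$ has zeros follows by adding a sufficiently small nonzero constant.

For general $P$, let $\xi$ be an independent standard Gaussian vector, and put $p=\langle\xi,P\rangle$. Given $x$ and $y$, with probability at least $1/2$ we have both
\[
|p(x)-p(y)|\ge\tfrac14\|P(x)-P(y)\|\qquad\text{and}\qquad|p(x)|\le2\|P(x)\|.
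\]
So the probability in the lemma is at most twice the scalar bound with $\kappa/8$.
\end{proof}

\subsection{From stability to small variance}

Put $\theta=1/(8r)$. Let $R''$ be a $\theta$-random subset of $R$, and let $R'=R\setminus R''$. Define $P(x)=p|_{R',x}$, viewed as a vector in $L^2(\{0,1\}^{R'})$. Obtain $y$ from $x$ by resampling $R''$.

Given $R'$, the map $P$ is a fixed polynomial of degree at most $r$ in the other coordinates. The set $R''$ is a random subset of those coordinates, of density $\rho\theta/(1-\rho+\rho\theta)\le\rho$. By Lemma \ref{lem:stable},
\begin{equation}\label{eq:upper}
\P\Big(\|P(x)-P(y)\|>\frac{\theta\eta}{4}\|P(x)\|\Big)\le\frac{Cr\rho^{1/14}}{\theta\eta}.
\end{equation}

Now condition instead on $R$ and on the bits of $x$ outside $R$. Suppose that $h=p|_{R,x}$ satisfies $\Var h>\eta\|h\|_2^2$, and normalize so that $\|h\|_2=1$. The variable $Y=\|P(x)-P(y)\|^2$ satisfies
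\[
\E Y=2\sum_U\hat h(U)^2\,\P(U\cap R''\ne\emptyset)\ge2\theta\eta .
\]

We next bound a fourth moment. Recall the hypercontractive inequality $\|f\|_4^2\le\sum_U3^{|U|}\hat f(U)^2$ \cite[Chapter 9]{OD}. Given $R''$, apply it to each Fourier coefficient of $P(x)$, as a function of the bits in $R''$. With Minkowski's and Jensen's inequalities, this gives
\[
\E\big[\|P(x)\|^4\mid R''\big]\le\Big(\sum_U3^{|U\cap R''|}\hat h(U)^2\Big)^2\le\sum_U9^{|U\cap R''|}\hat h(U)^2 .
\]
Thus $\E\|P(x)\|^4\le(1+8\theta)^r\le e$, and $\E Y^2\le16e\le44$. The Paley--Zygmund and Markov inequalities give
\[
\P(Y>\theta\eta)\ge\frac{\theta^2\eta^2}{44},\qquad
\P\Big(\|P(x)\|^2>\frac{16}{\theta\eta}\Big)\le\frac{\theta^2\eta^2}{88}.
\]
So the event in \eqref{eq:upper} has conditional probability at least $\theta^2\eta^2/88$. Comparing with \eqref{eq:upper} proves Lemma \ref{lem:restrict}. \qed

\section{Proofs of the applications}

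\begin{proof}[Proof of Theorem \ref{thm:subgraph}]
For part (1), choose
\[
\lambda=M^{504},\qquad B=\lambda^{D+1},\qquad d=\Big\lfloor\Big(\frac{\log L}{4\log B}\Big)^2\Big\rfloor .
\]
For suitable constants in \eqref{eq:hyp} we have $2\le d\le\log^2n$, $d\le n/4$ and $s\le\lambda^{d/8}$. Also $(g+1)d^4\lambda^{-1/56}\le1/\log n$. It remains to bound the low-degree advantage.

For every $z\in(0,1]$, the number of graphs on $v$ labeled vertices with at most $d$ edges is at most $z^{-d}e^{zv^2/2}$. Taking $z=\min\{1,d/v^2\}$ bounds this by $e^{2v\sqrt d}$. Each such graph has at most $\min\{d,v^2\}\le v\sqrt d$ edges. Hence
\begin{equation}\label{eq:count}
\sum_{F\text{ on }[v],\ |F|\le d}B^{|F|}\le(e^2B)^{v\sqrt d}\le L^{v/2}.
\end{equation}

Let $F$ be a set of at most $d$ edges that spans $v$ vertices and has $j$ components. To embed $F$ in $H$, place one edge of each component and then add one adjacent vertex at a time. So there are at most $(2m)^j\Delta^{v-2j}\le(\sqrt n/L)^v$ embeddings. Since $v\le2d\le n/2$, this gives $\P(F\subseteq S)\le(2/(L\sqrt n))^v$. Therefore
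\[
\LD_d(\cP,\tfrac12;B)\le\sum_{v\ge2}n^v\Big(\frac{4}{L^2n}\Big)^vL^{v/2}\le\frac1{L^2},
\]
as $L$ exceeds a large constant. Since $L\ge\log n$, Theorem \ref{thm:main} gives part (1).

For part (2), suppose first that $m\ge n^{1+\epsilon}$. Planting raises the mean number of edges by $m/2$, and the standard deviation is at most $n$ under both laws. So thresholding the number of edges succeeds.

Now suppose that $\Delta\ge n^{1/2+\epsilon}$, and fix an integer $j>1/(2\epsilon)$. For a graph $Y$ put $Q(Y)=\sum_v(2\deg_Y(v)-n+1)^{2j}$. Then $\E Q(X)=O_j(n^{j+1})$. With probability $1-o(1)$, the planted vertex of degree $\Delta$ alone contributes at least $(\Delta/2)^{2j}\gg n^{j+1}$ to $Q(X\cup S)$. So thresholding $Q$ succeeds. This test is one threshold gate applied to $n^{O(j)}$ AND gates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recovery}]
Fix $v$, and choose $\lambda,B,d$ for $\cC_v$ as in the previous proof. Let $\cP_v$ be the law of $S$ given $v\in A$. An edge set that spans $u$ vertices other than $v$ is contained in $S$ with $\cP_v$-probability at most $(k/n)^u$. By \eqref{eq:count},
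\[
\LD_d(\cP_v,\tfrac12;B)\le\sum_{u\ge1}n^u(k/n)^{2u}L^{(u+1)/2}\le 2/L .
\]
We may assume $L\ge\log^2n$ in \eqref{eq:hyp}. By Theorems \ref{thm:main} and \ref{thm:subgraph}, the event $\cC_v(X\cup S)\ne\cC_v(X)$ has probability at most $\zeta=C/\log n$, both unconditionally and given $v\in A$.

Put $A_0=\{v:\cC_v(X)=1\}$, which is independent of $A$. Then
\[
\E|(\hat A\setminus A_0)\cap A|\le\zeta k,\qquad \E|A_0\setminus\hat A|\le\zeta n .
\]
Outside an event of probability $\sqrt\zeta$, the inequality $|\hat A|\le k$ therefore implies $|A_0|\le k+\sqrt\zeta\,n$. Given $A_0$, the mean of $|A_0\cap A|$ is $k|A_0|/n$. So the expectation in the theorem is at most
\[
\zeta k+\sqrt\zeta\,k+\frac kn\big(k+\sqrt\zeta\,n\big)=O\big(k/\sqrt{\log n}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
We condition the prior as in \cite{DMW}. Fix $\xi\in(b/t,1/a)$, and put $\kappa=\min\{\xi t-b,\,1-2b,\,1-\xi a\}>0$. Choose $\delta_0>0$ with $4\delta_0\le t$ and $4\xi\delta_0\le\kappa$. Set
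\[
B=n^{\delta_0},\qquad\lambda=B^{1/(D+1)},\qquad d=\lceil\lambda^{1/500}\rceil,\qquad\delta=\delta_0/1000 .
\]
For large $n$, the circuits in the theorem have size at most $\lambda^{d/8}$, and $(g+1)d^4\lambda^{-1/56}=o(1)$.

Consider edge sets $F$ with $j\le d$ edges that span $v\le2d$ vertices. On a given vertex set there are at most $(4d^2)^j\le n^{3\delta_0j}$ of them, and $\P(F\subseteq S)\le(k/n)^vn^{-tj}$. The expected number of such $F\subseteq S$ with $j>\xi v$ is at most
\[
\sum_{v\ge2}k^v\sum_{j>\xi v}n^{-(t-3\delta_0)j}\le2\sum_{v\ge2}(2n^{-\kappa/4})^v=o(1).
\]
Let $\cP'$ be the prior conditioned on containing no such $F$. It is within $o(1)$ of $\cP$ in total variation, and
\[
\LD_d(\cP',q;B)\le4\sum_{v\ge2}\ \sum_{1\le j\le\xi v}4^v\,n^{(2b-1)v+(a-2t+4\delta_0)j}.
\]
The exponent of $n$ is linear in $j$. At $j=0$ it is at most $-\kappa v$. At $j=\xi v$ it equals $v[(\xi a-1)-2(\xi t-b)+4\xi\delta_0]$, which is also at most $-\kappa v$. So the sum is $o(1)$, and Theorem \ref{thm:main} applies.
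\end{proof}

\section{Omitted Proofs}\label{sec:omitted}

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
Write $\pi_T=\P(T\subseteq W)$, $\Sigma=\sum_{T\subseteq W}a_T$ and $\alpha=\P(\Sigma\ge1)$. Suppose that $\alpha>4\sqrt\Lambda$. Define
\[
\nu(T)=\E\Big[\one\{\Sigma\ge1,\ T\subseteq W\}\,\frac{a_T}{\Sigma}\Big].
\]
Then $\sum_T\nu(T)=\alpha$ and $\nu(T)\le a_T\pi_T$. Also $\sum_{T\supseteq U}\nu(T)\le\pi_U$ for every $U$. Put
\[
Y_1=\sum_{T\subseteq R}\nu(T)\sigma^{-|T|},\qquad Y_2=\sum_{T\subseteq R}\pi_T^2\sigma^{-2|T|}.
\]
We have $\E Y_1=\alpha$ and $\E Y_2=\Lambda$. Moreover,
\[
\E Y_1^2=\sum_{T,T'}\nu(T)\nu(T')\sigma^{-|T\cap T'|}
=\sum_{|U|\le d}\Big(\frac1\sigma-1\Big)^{|U|}\Big(\sum_{T\supseteq U}\nu(T)\Big)^2\le\alpha^2+\Lambda .
\]
By Chebyshev's and Markov's inequalities, $Y_1\ge\alpha/2$ and $Y_2\le\alpha^2/4$ both hold with probability at least $1-8\Lambda/\alpha^2>1/2$. By Cauchy--Schwarz, $Y_1^2\le Y_2\sum_{T\subseteq R}a_T^2$. So $\sum_{T\subseteq R}a_T^2\ge1$ on that event, contrary to the hypothesis.
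\end{proof}

For Lemmas \ref{lem:sign} and \ref{lem:scale} we may assume $r\le\sqrt m$, since otherwise both are trivial. We work in the space of real functions on $\{0,1\}^m$ with the counting inner product. Operators are matrices indexed by points of the cube, and a function is identified with the operator of multiplication by it. Let $\mathcal V_k$ be the space of polynomials of degree at most $k$.

A \emph{flag} is a chain of subspaces $\mathcal F_0\subset\dots\subset\mathcal F_m$ with $\dim\mathcal F_k=\dim\mathcal V_k$. We set $\mathcal F_{-1}=0$, and $\mathcal F_k=\mathcal F_m$ for $k>m$. The \emph{grading} of the flag is $\mathsf M=\sum_kk\mathsf E_k$, where $\mathsf E_k$ is the orthogonal projection onto $\mathcal F_k\cap\mathcal F_{k-1}^\perp$. The method of gradings comes from \cite{GL}. We claim no novelty for the next lemma or for the proof of Lemma \ref{lem:sign}, and include them to keep the paper self-contained.

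\begin{lemma}\label{lem:flags}
If two flags satisfy $\mathcal F_k\subseteq\mathcal F'_{k+r}$ for all $k$, then $\|\mathsf M-\mathsf M'\|_\HS^2\le3r\sqrt m\,2^m$.
\end{lemma}

\begin{proof}
The numbers $2^{-m}\tr(\mathsf E_j\mathsf E'_k)$ are nonnegative, and form the joint law of two $\mathrm{Bin}(m,1/2)$ variables $J,K$. We have $K\le J+r$ and $2^{-m}\|\mathsf M-\mathsf M'\|_\HS^2=\E(J-K)^2$.

For $\phi(u)=u|u|$ and $u\ge v$ one has $(u-v)^2\le2(\phi(u)-\phi(v))$. Since $J$ and $K$ have the same law,
\begin{align*}
\E(J-K)^2+r^2=\E(J+r-K)^2&\le2\,\E\big[\phi(K-\tfrac m2+r)-\phi(K-\tfrac m2)\big]\\
&\le4r\,\E|K-\tfrac m2|+2r^2\le2r\sqrt m+2r^2 .
\end{align*}
The claim follows from $r\le\sqrt m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sign}]
By adding a small positive constant, we may assume that $p$ is nowhere zero. Put $f=\sgn p$, $u=|p|^{1/2}$ and $\chi(z)=(-1)^{|z|}$. Let $\mathsf M$ be the grading of the flag $u\mathcal V_k$, and put $\mathsf A=\mathsf M-m/2$. Then $\|\mathsf A\|_\HS^2=2^mm/4$.

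We have $(u\mathcal V_{m-k-1})^\perp=\chi u^{-1}\mathcal V_k$. So, with $h=f\chi$, the grading of the flag $fu^{-1}\mathcal V_k$ is $h(m-\mathsf M)h$. Also $u\mathcal V_k=fu^{-1}p\,\mathcal V_k\subseteq fu^{-1}\mathcal V_{k+r}$. Lemma \ref{lem:flags} therefore gives
\begin{equation}\label{eq:anti}
4\sum_{h(z)=h(w)}\mathsf A(z,w)^2=\|\mathsf A+h\mathsf Ah\|_\HS^2\le3r\sqrt m\,2^m .
\end{equation}

Let $\mathsf Z_i$ be multiplication by $(-1)^{z_i}$. It is symmetric and maps $u\mathcal V_k$ into $u\mathcal V_{k+1}$. Hence $\mathsf E_j\mathsf Z_i\mathsf E_k=0$ for $|j-k|>1$. This has two consequences for $[\mathsf M,\mathsf Z_i]=\sum_{j,k}(j-k)\mathsf E_j\mathsf Z_i\mathsf E_k$. First, its squared Hilbert--Schmidt norm is at most $\|\mathsf Z_i\|_\HS^2=2^m$. Second, it equals $(\mathsf U\mathsf Z_i\mathsf U^{-1}-\mathsf U^{-1}\mathsf Z_i\mathsf U)/(2\mathrm i)$ for the unitary $\mathsf U=e^{\mathrm i\pi\mathsf M/2}$, so its operator norm is at most $1$.

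The entries of this commutator are $\pm2\mathsf A(z,w)$ when $z_i\ne w_i$, and $0$ otherwise. Thus $|\mathsf A(z,w)|\le1/2$ for $z\ne w$. Summing the Hilbert--Schmidt bound over $i$ gives
\[
\sum_{z,w}\mathrm{dist}(z,w)\,\mathsf A(z,w)^2\le 2^mm/4=\sum_{z,w}\mathsf A(z,w)^2 .
\]
So the squared entries at Hamming distance at least two sum to no more than the squared diagonal entries.

The left side of \eqref{eq:anti} includes the diagonal and all neighboring pairs with $f(z)\ne f(w)$. Hence the neighboring pairs with $f(z)=f(w)$ carry squared mass at least $2^m(m/4-\frac32r\sqrt m)$. Each such ordered pair carries at most $1/4$. They therefore make up a fraction at least $1-6r/\sqrt m$ of all $m2^m$ ordered neighboring pairs.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scale}]
Put $\ell=\ln|p|$. Let $\Pi_k$ be the orthogonal projection onto $p\mathcal V_k$, and let $\mathsf M=\sum_{k<m}(I-\Pi_k)$ be the grading of this flag. We show that $\mathsf M$ has large entries on most edges of the cube, but little mass on pairs where $\ell$ differs greatly.

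The grading $\mathsf M'$ of the flag $\mathcal V_k$ has entry $-1/2$ at every neighboring pair. Since $p\mathcal V_k\subseteq\mathcal V_{k+r}$, Lemma \ref{lem:flags} applies to $\mathsf M$ and $\mathsf M'$. It gives
\begin{equation}\label{eq:edges}
\P\big(|\mathsf M(z,z')|<1/4\big)\le48r/\sqrt m .
\end{equation}

We claim that for every $k$,
\begin{equation}\label{eq:scales}
\sum_{z,w}\Pi_k(z,w)^2\,|\ell(z)-\ell(w)|\le m2^m .
\end{equation}
Let $n_k=\dim\mathcal V_k$. Let $\Phi$ be the $2^m\times n_k$ matrix whose columns are the $\pm1$-valued characters of degree at most $k$. Put $\omega=2\ell$, and write $\Phi_J$ for the rows indexed by $J$. By the Cauchy--Binet formula,
\[
\psi(t):=\ln\det\big(\Phi^{\top}e^{t\omega}\Phi\big)=\ln\sum_{|J|=n_k}\det(\Phi_J)^2\exp\Big(t\sum_{z\in J}\omega(z)\Big).
\]
The second expression shows that $\psi$ is convex. The first gives $\psi(0)=n_km\ln2$. Since $\Pi_k=p\Phi(\Phi^\top p^2\Phi)^{-1}\Phi^\top p$, it also gives $\psi'(1)=\sum_z\Pi_k(z,z)\omega(z)$.

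Choose a basis $J$ of the row space of $\Phi$ greedily, in decreasing order of $\omega$. Then $|J\cap\Omega_t|=\rank\Phi_{\Omega_t}$ for every set $\Omega_t=\{z:\omega(z)>t\}$. The determinant of $\Phi_J$ is a nonzero integer, so $\psi(1)\ge\sum_{z\in J}\omega(z)$. Using $\psi'(1)\ge\psi(1)-\psi(0)$ and $\tr\Pi_k=|J|$, we obtain
\begin{equation}\label{eq:det}
\int_{-\infty}^{\infty}\Big(\rank\Phi_{\Omega_t}-\sum_{z\in\Omega_t}\Pi_k(z,z)\Big)dt
=\sum_{z\in J}\omega(z)-\psi'(1)\le\psi(0)\le m2^m .
\end{equation}

The principal submatrix of $\Pi_k$ on $\Omega_t$ has the same rank as $\Phi_{\Omega_t}$. Its nonzero eigenvalues $\mu$ lie in $(0,1]$. So the integrand in \eqref{eq:det} equals
\[
\sum_\mu(1-\mu)\ \ge\ \sum_\mu\mu(1-\mu)=\sum_{z\in\Omega_t,\ w\notin\Omega_t}\Pi_k(z,w)^2,
\]
where the last step uses $\Pi_k^2=\Pi_k$. The integral of the right side over $t$ is the left side of \eqref{eq:scales}. This proves the claim.

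For $z\ne w$ we have $\mathsf M(z,w)^2\le m\sum_{k<m}\Pi_k(z,w)^2$. Hence \eqref{eq:scales} gives
\[
\sum_{z,w}\mathsf M(z,w)^2\,|\ell(z)-\ell(w)|\le m^32^m .
\]
It follows that $|\mathsf M(z,z')|\ge1/4$ and $|\ell(z)-\ell(z')|>m^{5/2}$ hold together with probability at most $16/\sqrt m$. Adding \eqref{eq:edges} proves the lemma.
\end{proof}

\section{Proof of the converse, Theorem \ref{thm:converse}}

\subsection{A polynomial with large mean for most hidden sets}

For a set $S$, let $u(S)$ be the vector with entries $\odds(q')^{-|T|/2}\one\{T\subseteq S\}$, for $1\le|T|\le d$. Then $\LD_d(\cP',q')=\|\E_{\cP'}u\|^2$.

As $\cP'$ ranges over the $\alpha$-parts of $\cP$, the vectors $\E_{\cP'}u$ form a compact convex set. Let $w$ be the unit vector in the direction of its point of least norm. Then $\langle w,\E_{\cP'}u\rangle\ge\sqrt K$ for every $\alpha$-part. Consequently
\begin{equation}\label{eq:most}
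\P\big(\langle w,u(S)\rangle\ge\sqrt K\big)\ge1-\alpha,
\end{equation}
since otherwise conditioning on the complementary event would give a contradiction.

Let $\varphi_T(x)=\prod_{i\in T}(x_i-q')/\sqrt{q'(1-q')}$ be the orthonormal basis at noise level $q'$, and put $f=\sum_Tw_T\varphi_T$. Let $X'$ be an independent random set, with density chosen so that $X\cup X'$ is $q'$-random. Then
\[
\E f(X\cup X')^2=1,\qquad\E f(X\cup X'\cup S)=\langle w,u(S)\rangle\quad\text{for each fixed }S .
\]

\subsection{The test}

A large mean does not ensure that $f$ is usually large. We therefore average its square over the added noise, and define
\[
Q(y)=\E_{X'}f(y\cup X')^2 .
\]
This is a polynomial of degree at most $2d$. It is nonnegative on the cube and $\E Q(X)=1$. Markov's inequality gives the first claim of the theorem.

Put $\tau=q/q'$. We may assume that $\tau d\le1/9$, since otherwise the second claim is trivial. Fix $S$ in the event \eqref{eq:most}, and put $h(x)=f(x\cup S)$. This function has degree at most $d$, and its $L^2$ norm at noise level $q'$ satisfies $\|h\|\ge\E h\ge\sqrt K$.

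Let $h_0(X')=\E[h(X\cup X')\mid X']$. For a single coordinate $i$, a direct computation shows that $\E[\varphi_{\{i\}}(X\cup X')\mid X']$ has mean $0$ and variance $1-\tau$. By independence of the coordinates,
\[
\|h_0\|^2=\sum_T(1-\tau)^{|T|}\langle h,\varphi_T\rangle^2\ge(1-\tau d)\|h\|^2 .
\]
Hence $\E(h(X\cup X')-h_0(X'))^2\le\tau d\|h\|^2$. By Markov's inequality, with probability at least $1-9\tau d$ over $X$, the functions $h(X\cup\cdot)$ and $h_0$ are within $\|h\|/3$ of each other in $L^2(X')$. For such $X$,
\[
\sqrt{Q(X\cup S)}=\|h(X\cup\cdot)\|_{L^2(X')}\ge\|h_0\|-\frac{\|h\|}3\ge\frac{\|h\|}2\ge\frac{\sqrt K}2 .
\]
Together with \eqref{eq:most}, this proves the second claim. \qed

\subsection{Proof of Corollary \ref{cor:threshold}}

For (1), define $q'$ by $\odds(q')=\epsilon\odds(q_*)$. Then $q'\ge\epsilon q_*$, so $dq/q'\le\epsilon$. Every $\alpha$-part has $\LD_d(\cP',q')\ge1/\epsilon$. Theorem \ref{thm:converse} with $K=1/\epsilon$ gives a test with advantage at least $1-\alpha-13\epsilon$. It is one threshold gate applied to the at most $(N+1)^{2d}$ monomials of $Q$.

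For (2), take an $\alpha$-part with $\LD_d(\cP',q_*)=1$. Choose $\lambda=((g+1)d/\epsilon)^{O(1)}$ so that $\lambda\ge2^8$ and the last term in Theorem \ref{thm:main} is at most $\epsilon/2$. For large $C$, the hypothesis gives $\odds(q)\ge64\epsilon^{-2}\lambda^{D+1}\odds(q_*)$. Hence $\LD_d(\cP',q;\lambda^{D+1})\le\epsilon^2/64$, and the advantage under $\cP'$ is at most $\epsilon$. Since $\cP=\alpha\cP'+(1-\alpha)\cP''$ for some prior $\cP''$, the claim follows. \qed

\end{document}
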